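\documentclass[a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{invariant}{Invariant}

\newcommand{\unsat}{\operatorname{unsat}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}

\title{Tight Lower Bounds for Graph Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The genus of an $n$-vertex graph can be found in time $2^{O(n^2\log n)}$ by trying all rotation systems. The problem has been known to be NP-hard since 1989, but the known hardness proofs leave room for an algorithm with running time $2^{O(n)}$.

We show that the exponent $2$ is the right one. We give a polynomial-time reduction from $3$-SAT with $s$ clauses to the genus problem on $s^{1/2+o(1)}$ vertices. Hence, under the Satisfiability Hypothesis, the genus cannot be computed in time $2^{O(n^{2-\varepsilon})}$ for any $\varepsilon>0$. The same holds for the non-orientable genus and for deciding whether a graph triangulates a surface. The reduction also shows that the genus of dense graphs, which has an efficient approximation scheme, has no scheme with running time $2^{\mathrm{poly}(1/\varepsilon)}n^{O(1)}$ under the same hypothesis.
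\end{abstract}

\section{Introduction}

The \emph{genus} of a graph is the least $g$ such that the graph can be drawn without crossings on the sphere with $g$ handles. Its complexity was one of the twelve open problems listed by Garey and Johnson~\cite{GJ}. Thomassen~\cite{T89} proved that it is NP-hard. Hardness was later extended to cubic graphs~\cite{T97}, to apex graphs~\cite{M01}, and to the question whether a given graph triangulates a surface~\cite{T93}. For every fixed $g$ there is a linear-time algorithm~\cite{M99,KMR}, but its dependence on $g$ is at least exponential, and $g$ can be quadratic in the number $n$ of vertices. Trying all cyclic orders of the edges around the vertices takes time $2^{O(n^2\log n)}$. As far as we know, no algorithm achieves $2^{O(n^{2-\varepsilon})}$, and no lower bound has excluded even $2^{O(n)}$. The reductions above cannot do so, because their output has at least as many vertices as their input.

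Kowalik and Soca{\l}a~\cite{KS} closed a gap of this kind for list edge coloring. They observed that a graph on $O(\sqrt s)$ vertices has enough edges to hold a formula with $s$ clauses. In their reduction each variable travels along an alternating path through a sequence of layers, and each vertex is shared by many unrelated paths. The lists keep these paths from interfering with each other. We apply their idea to the genus, where the input is a bare graph and no lists are available.

The lower bound of~\cite{KS} assumes the Exponential Time Hypothesis, which has recently been refuted (see~\cite{MIT}). We therefore use the weaker Satisfiability Hypothesis (SH) of Stearns and Hunt~\cite{SH}, recalled in Section~\ref{sec:pre}. Our reduction itself is unconditional. Throughout the paper, a graph is \emph{dense} if its minimum degree is at least $\alpha n$, where $\alpha>0$ is an absolute constant that comes from the construction.

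\begin{theorem}\label{th:main}
Unless SH fails, there is no $\varepsilon>0$ such that the genus of dense $n$-vertex graphs can be computed in time $2^{O(n^{2-\varepsilon})}$. The same holds for the non-orientable genus, for the Euler genus, and for deciding whether the graph triangulates an orientable surface, a non-orientable surface, or any surface.
\end{theorem}

Thus exhaustive search is optimal up to a factor $n^{o(1)}$ in the exponent.

Approximation behaves differently. Jing and Mohar~\cite{JM} compute a $(1+\varepsilon)$-approximation of the genus of a graph with $\Omega(n^2)$ edges in time $f(\varepsilon)n^2$. Their algorithm is based on the regularity lemma, and $f$ grows very fast. For many dense optimization problems, such as maximum cut, one can take $f(\varepsilon)=2^{\mathrm{poly}(1/\varepsilon)}$. We show that the genus is not among them.

\begin{theorem}\label{th:apx}
There is a constant $c$ such that it is NP-hard to approximate the genus of dense $n$-vertex graphs within a factor of $1+2^{-c\sqrt{\log n}}$. Consequently, unless SH fails, no algorithm computes a $(1+\varepsilon)$-approximation for dense graphs in time $2^{(1/\varepsilon)^{o(\log(1/\varepsilon))}}n^{O(1)}$.
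\end{theorem}

Finally, we obtain a sparsification lower bound of the kind proved for other graph problems in~\cite{DvM,JP}. It does not depend on SH.

\begin{theorem}\label{th:sparse}
Let $\varepsilon>0$. Unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$, no polynomial-time algorithm turns the question whether an $n$-vertex graph has genus at most $g$ into an equivalent instance, of any fixed problem, with $O(n^{2-\varepsilon})$ bits.
\end{theorem}

Apart from the plan of~\cite{KS}, the proofs use several classical tools. Truth values are encoded by the toroidal gadget of Holyer~\cite{Holyer}, in a tripartite form as in Colbourn~\cite{Colbourn}. The role of the lists is taken over by the convexity argument of Behrend~\cite{Behrend} and Ruzsa and Szemer\'edi~\cite{RS}; Dell and van Melkebeek~\cite{DvM} also used it to avoid unwanted cliques in a reduction. We further need the triangular embedding of $K_{M,M,M}$~\cite{White,RY}. Joining triangulations along removed faces is common in constructions of embeddings, see e.g.~\cite{GGS}. The main difficulty specific to our problem is that the faces around each vertex must close up into a single disk, although that vertex takes part in many independent choices.

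\section{Preliminaries}\label{sec:pre}

We write $[k]$ for $\{0,\ldots,k-1\}$, and logarithms are binary. All graphs are simple. An \emph{arc} of a graph is an ordered pair of adjacent vertices. A \emph{triangle decomposition} is a set of triangles that contains every edge exactly once. A clause is viewed as a set of literals. For a CNF formula $\varphi$, let $\unsat(\varphi)$ be the least number of clauses violated by an assignment.

\paragraph*{Satisfiability Hypothesis.}
We use SH~\cite{SH} in the following equivalent form~\cite[Section~2]{MIT}: for no $\varepsilon>0$ can $3$-SAT with $s$ clauses be solved in time $2^{O(s^{1-\varepsilon})}$.

Call a CNF formula \emph{sparse} if every clause has between one and three literals and every variable occurs in at most five clauses. The first lemma below is elementary, and the second is a form of the PCP theorem.

\begin{lemma}[\cite{Tovey}]\label{lem:tovey}
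A $3$-CNF formula with $s$ clauses can be turned in polynomial time into a sparse formula with $O(s)$ clauses that is satisfiable if and only if the original one is.
\end{lemma}

\begin{lemma}[\cite{Feige}]\label{lem:pcp}
For some $\rho>0$ it is NP-hard to distinguish, for a sparse formula $\varphi$ with $s$ clauses, between $\unsat(\varphi)=0$ and $\unsat(\varphi)\ge\rho s$.
\end{lemma}

We also need routing in the Bene\v{s} network.

\begin{lemma}[\cite{Benes,Waksman}]\label{lem:benes}
Given a permutation $\theta$ of $\{0,1\}^k$, one can find in time $2^{O(k)}$ permutations $\theta_0=\mathrm{id},\theta_1,\ldots,\theta_{2k-1}=\theta$ of $\{0,1\}^k$ such that $\theta_i(x)$ and $\theta_{i+1}(x)$ differ in at most one bit, for all $i$ and $x$.
\end{lemma}

\paragraph*{Embeddings.}
We refer to~\cite{MT} for the standard facts used here. The \emph{Euler genus} of a surface is $2g$ for the sphere with $g$ handles and $g$ for the sphere with $g$ crosscaps. For a connected graph $G$ with $n$ vertices and $m$ edges let
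\[\beta(G)=(m-3n+6)/3.\]
By Euler's formula, if $G$ triangulates a surface, then this surface has Euler genus $\beta(G)$.

A \emph{face system} of $G$ is a family of closed walks, called faces, which together traverse every arc exactly once. We write $(u,v,w)$ for the closed walk $u\to v\to w\to u$. A face system defines a permutation $\pi_v$ of the neighbors of each vertex $v$: we have $\pi_v(u)=w$ when $u,v,w$ are consecutive on a face. The cycles of $\pi_v$ are the \emph{rings} at $v$. If $G$ is connected and each vertex has exactly one ring, then gluing a disk along each face embeds $G$ in an orientable surface. If moreover all faces have length three, we call the face system an \emph{oriented triangulation}.

\begin{lemma}\label{lem:euler}
Let $G$ be a connected graph of minimum degree at least $3$, embedded in a surface of Euler genus $\gamma$. Then $\gamma\ge\beta(G)$, and there is a set $F$ of triangles of $G$ such that all but at most $12(\gamma-\beta(G))$ edges lie in exactly two members of $F$.
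\end{lemma}

\begin{proof}
We may assume that the embedding is cellular, since replacing faces by disks does not increase $\gamma$. Let $t_1,t_2,\ldots\ge3$ be the lengths of the faces. Euler's formula gives $\sum_i(t_i-3)=3(\gamma-\beta(G))$. As $t\le4(t-3)$ for $t\ge4$, the faces longer than $3$ have total length at most $12(\gamma-\beta(G))$. No triangle bounds two faces, because its vertices would then have degree two. So we can take for $F$ the boundaries of the faces of length $3$.
\end{proof}

\section{Hardness of Triangulating Graphs of Bounded Degree}\label{sec:sparse}

We first encode a formula in a graph of bounded degree. This graph still has too many vertices, but it comes with two extra structures that will let us shrink it in Section~\ref{sec:dense}.

A \emph{layout} of a graph in $\{0,1\}^k$ assigns a string $\pos(v)$ to every vertex $v$ so that the strings of adjacent vertices differ in at most one bit. Its \emph{load} is the largest number of vertices with the same string.

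A \emph{marked graph} is a connected graph $\Gamma$ together with a set of \emph{free} vertices and, for every vertex $v$, a closed walk $t_v=(v,p,q)$ in which $p$ and $q$ are free. The walks $t_v$, called \emph{marks}, must be pairwise arc-disjoint. An edge is \emph{critical} if neither of its ends is free. The \emph{defect} $\dfc(\Gamma)$ is the minimum, over all sets $F$ of triangles of $\Gamma$, of the number of critical edges that do not lie in exactly two members of $F$. Informally, the formula is checked on the critical edges, while the marks are places where the surface may later be modified.

\begin{lemma}\label{lem:sparse}
Given a sparse formula $\varphi$ with $s$ clauses, one can compute in polynomial time an integer $d$ with $d^2=\frac12\log s+O(\sqrt{\log s})$, a marked graph $\Gamma$ of maximum degree $O(1)$ with at least $s$ edges, and a layout of $\Gamma$ in $\{0,1\}^{2d^2}$ of load $O(d^2)$, such that
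\begin{enumerate}[(a)]
\item if $\varphi$ is satisfiable, then $\Gamma$ has an oriented triangulation in which every mark is a face;
\item $\unsat(\varphi)=O(\dfc(\Gamma))$.
\end{enumerate}
\end{lemma}

The proof takes the rest of this section. We first make the variable--clause incidence graph of $\varphi$ connected. To do so, pick a variable $x_i$ in the $i$-th component and add the clauses $\{x_i,x_{i+1},z_i\}$ with new variables $z_i$. This preserves $\unsat(\varphi)$ and at most doubles the number of clauses. Every variable now occurs in at most seven clauses.

\paragraph*{Step 1: exact cover.}
Create an element for each variable $x$, an element for each clause $C$, and an element $(C,\ell)$ for each $\ell\in C$. For each literal $\ell$, with variable $x$, and for each nonempty subset $A$ of a clause $C$, create the sets
\[S_\ell=\{x\}\cup\{(C,\neg\ell):\neg\ell\in C\},\qquad S_{C,A}=\{C\}\cup\{(C,\ell):\ell\in A\}.\]
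The incidence graph $I$ of this set system is connected and bipartite. It has $\Theta(s)$ nodes and maximum degree at most $8$. Let $d$ be the least positive integer with $2^{2d^2}\ge|V(I)|$, and put $k=2d^2$.

Replace each edge $Se$ of $I$, where $S$ is a set and $e$ an element, by a path
\[S,\ e_1,\ T_1,\ e_2,\ T_2,\ \ldots,\ e_{2k},\ T_{2k},\ e\]
with new elements $e_i$ and new sets $T_i$. The result is the incidence graph $J$ of a new set system. These paths play the part of the alternating paths of~\cite{KS}: if a family of sets covers each $e_i$ exactly once, then it contains every second set of the path, so it contains $T_{2k}$ if and only if it contains $S$.

To lay out $J$, give the nodes of $I$ distinct strings in $\{0,1\}^k$ and split $E(I)$ into eight matchings. For each matching, extend the map $\pos(S)\mapsto\pos(e)$ given by its edges to a permutation $\theta$. Apply Lemma~\ref{lem:benes}, and let $\theta_i=\theta$ for $i\ge2k$. Place the $i$-th inner node of the path replacing $Se$ at $\theta_i(\pos(S))$. This is a layout of load at most $32k+1$.

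\begin{claim}\label{cl:cover}
If $\varphi$ is satisfiable, then $J$ has an exact cover. If some family of sets of $J$ covers all but $b$ elements exactly once, then $\unsat(\varphi)\le7b$.
\end{claim}

\begin{proof}
Given a satisfying assignment, take $S_\ell$ for every true literal $\ell$, and $S_{C,A}$ for every clause $C$, where $A$ is the set of true literals of $C$. This is an exact cover of $I$, and it extends along the paths to an exact cover of $J$.

For the second part, restrict the family to the sets of $I$. An element $e$ of $I$ is covered exactly once by the restriction, provided that $e$ and all new elements on the paths ending in $e$ were covered exactly once in $J$. So at most $b$ elements of $I$ fail. Make $x$ true if and only if $S_x$ is in the family. Let $C$ be a clause such that none of $C$, the pairs $(C,\ell)$ and the variables of $C$ fails. Some $S_{C,A}$ is in the family. For $\ell\in A$ the set $S_{\neg\ell}$ is then not in the family, so $S_\ell$ is, and $\ell$ is true. Each failing element affects at most seven clauses.
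\end{proof}

\paragraph*{Step 2: triangle decomposition.}
This step is Holyer's construction~\cite{Holyer}. Consider the toroidal grid on $\Z_{48}^2$ in which $v$ is adjacent to $v\pm(1,0)$, $v\pm(0,1)$ and $v\pm(1,1)$. Its triangles are the \emph{white} triangles $\{v,v+(1,0),v+(1,1)\}$ and the \emph{black} triangles $\{v,v+(0,1),v+(1,1)\}$. Every edge lies in one triangle of each kind.

To make a \emph{hole at $v$}, delete the three edges of the black triangle $\{v,v+(0,1),v+(1,1)\}$. This destroys that triangle and three white ones. The other six edges of these white triangles form the induced cycle
\[v,\quad v+(1,0),\quad v+(1,1),\quad v+(1,2),\quad v+(0,1),\quad v+(-1,0),\]
which we call the \emph{hexagon} of the hole.

The \emph{gadget} of a set $S$ of $J$ is a copy of the grid with holes at $(6j,0)$ for $j\in[|S|]$, one for each element of $S$. Let $D$ be the graph obtained from the gadgets by identifying, via translation, all hexagons that belong to the same element. It is connected and has bounded degree. The map $\kappa(i,j)=i+j\bmod3$ is preserved by the identifications and is a proper $3$-coloring of $D$.

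\begin{claim}\label{cl:decomp}
If $\varphi$ is satisfiable, then $D$ has a triangle decomposition. If all but $b$ edges of $D$ lie in exactly one member of a set $F$ of triangles, then $\unsat(\varphi)=O(b)$.
\end{claim}

\begin{proof}
The vertices of the hexagons induce disjoint $6$-cycles in $D$. Hence every triangle has a vertex outside the hexagons, and so it lies in exactly one gadget. In a gadget, the black triangles cover every edge once, and the white triangles cover once exactly the edges outside the hexagons. Given an exact cover of $J$, take the black triangles in the gadgets of its sets and the white triangles in all other gadgets. This is a triangle decomposition.

For the second part, note that any two triangles of a gadget are linked by a sequence of its triangles in which consecutive ones share an edge. This holds in the full grid, and a sequence can be diverted around a hole through the triangles touching its hexagon. Each shared edge lies in just two triangles of $D$, one white and one black. Therefore, in a gadget that has none of the $b$ exceptional edges, $F$ consists either of all black triangles or of all white triangles. Choose the sets whose black triangles all belong to $F$. An element is covered exactly once unless the gadget of a set containing it has an exceptional edge. There are $O(b)$ such elements, and Claim~\ref{cl:cover} applies.
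\end{proof}

\paragraph*{Step 3: mirror copies.}
A triangle decomposition supplies one of the two faces at each edge. The other face must be fixed in advance, and it must give a single ring at each vertex whichever decomposition is used. We achieve this by letting every vertex also carry a mirror image of its triangles.

Orient each edge of $D$ from color $i$ to color $i+1\bmod3$, so that all triangles become directed cycles. For every $\sigma\in\Z_2^3$, with coordinates indexed by the three colors, take a copy $D_\sigma$ of $D$ with vertices $v_\sigma$. Identify $v_\sigma$ with $v_{\sigma'}$ whenever $\sigma$ and $\sigma'$ differ only in coordinate $\kappa(v)$. Call the resulting connected graph $D^*$. The two ends of an edge $u_\sigma v_\sigma$ together determine $\sigma$, so the eight copies are edge-disjoint.

\begin{claim}\label{cl:copies}
Every triangle of $D^*$ lies in a single copy $D_\sigma$.
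\end{claim}

\begin{proof}
The triangle projects to a triangle of $D$, whose vertices have three different colors. Let its edges come from the copies $\sigma_1,\sigma_2,\sigma_3$. Each of $\sigma_1+\sigma_2$, $\sigma_2+\sigma_3$, $\sigma_3+\sigma_1$ is supported on one coordinate, and these three coordinates are different. The three vectors sum to zero, so each of them is zero.
\end{proof}

Orient $D_\sigma$ like $D$ if $\sigma$ has even weight, and in the opposite way otherwise. An arc of $D^*$ is \emph{forward} if it agrees with this orientation, and \emph{backward} otherwise. We now partition the backward arcs into closed walks, called \emph{seams}.

Let $x=v_\sigma=v_{\sigma'}$ be a vertex of $D^*$, where $\sigma$ has even and $\sigma'$ has odd weight. Let $u^1,\ldots,u^h$ be the in-neighbors of $v$ in $D$, with indices modulo $h$, and let $w$ range over its out-neighbors. Backward arcs enter $x$ from the vertices $w_\sigma$ and $u^i_{\sigma'}$, and they leave $x$ towards the vertices $w_{\sigma'}$ and $u^i_\sigma$. The seams pass through $x$ according to the rule
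\begin{equation}\label{eq:seam}
\pi_x(w_\sigma)=w_{\sigma'},\qquad \pi_x(u^i_{\sigma'})=u^{i+1}_\sigma .
\end{equation}
In both cases the entering and the leaving arc project to directed edges of $D$ with the same head. So all edges of a seam project to edges with a common head, which we call the \emph{center} of the seam. In particular, seams have bounded length. Every edge of $D^*$ occurs exactly once in exactly one seam, so seams have length at least three.

\begin{claim}\label{cl:ring}
Take a triangle decomposition of $D$, copy it to every $D_\sigma$, and traverse all these triangles forward. Together with the seams they form a face system of $D^*$ with exactly one ring at each vertex.
\end{claim}

\begin{proof}
The triangles use each forward arc once, and the seams use each backward arc once. Let $x$ be as above, and let $w^i$ be the third vertex of the triangle of the decomposition that contains $u^iv$. Then $w^1,\ldots,w^h$ are the out-neighbors of $v$. The two copies of this triangle at $x$ give $\pi_x(u^i_\sigma)=w^i_\sigma$ and $\pi_x(w^i_{\sigma'})=u^i_{\sigma'}$. Together with~\eqref{eq:seam} we get
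\[u^i_\sigma\mapsto w^i_\sigma\mapsto w^i_{\sigma'}\mapsto u^i_{\sigma'}\mapsto u^{i+1}_\sigma,\]
so $\pi_x$ is a single cycle.
\end{proof}

\paragraph*{Step 4: caps.}
For every seam $x_1,\ldots,x_t$ add new vertices $y_1,\ldots,y_t$, $r_1,\ldots,r_{2t}$, $o$ and $o'$. Indices of $x$ and $y$ are taken modulo $t$, and indices of $r$ modulo $2t$. Add all missing edges of the following faces, for $1\le i\le t$ and $2\le j\le2t$:
\begin{gather*}
(x_i,x_{i+1},y_i),\quad(x_i,y_i,r_{2i}),\quad(x_{i+1},r_{2i+1},y_i),\quad(x_i,r_{2i},r_{2i-1}),\quad(y_i,r_{2i+1},r_{2i}),\\
(r_j,r_{j+1},o),\quad(r_1,r_2,o'),\quad(o,o',r_2),\quad(o',o,r_1).
\end{gather*}
These faces form a consistently oriented triangulated disk whose boundary is glued along the seam. We call it the \emph{cap} of the seam. A seam may repeat vertices, but no parallel edges arise: the only neighbors of $y_i$ in $D^*$ are $x_i\ne x_{i+1}$, and every other new vertex has at most one neighbor in $D^*$.

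Let $\Gamma$ be $D^*$ with all the caps. It is connected, has bounded degree, and has at least $s$ edges. Its free vertices are the vertices $r_j$, $o$ and $o'$ of all caps. For each vertex of $D^*$ pick one occurrence $x_i$ on a seam, and let its mark be $(x_i,r_{2i},r_{2i-1})$. The mark of $y_i$ is $(y_i,r_{2i+1},r_{2i})$. The mark of a free vertex is the face in the second displayed line that starts with it. The marks are distinct faces of caps, so they are arc-disjoint.

To lay out $\Gamma$, place the vertices of a hexagon at the position of its element, and the other vertices of a gadget at the position of its set. Place each $v_\sigma$ at the position of $v$, and the new vertices of a cap at the position of the center of its seam. Adjacent vertices are thus assigned to equal or adjacent nodes of $J$, and each node receives $O(1)$ vertices. So we obtain a layout of load $O(d^2)$.

It remains to verify (a) and (b). If $\varphi$ is satisfiable, then Claims~\ref{cl:decomp} and~\ref{cl:ring} embed $D^*$ in an orientable surface so that the seams are the only faces that may fail to be triangles. Filling each seam with its cap gives (a).

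For (b), let $F$ be a set of triangles that attains $\dfc(\Gamma)$. Consider an edge $x_ix_{i+1}$ of the copy $D_0$, named after its seam. Both $x_ix_{i+1}$ and $x_iy_i$ are critical. Suppose that each of them lies in exactly two members of $F$. The only common neighbors of $x_i$ and $y_i$ are $x_{i+1}$ and $r_{2i}$, so the triangle $x_ix_{i+1}y_i$ is in $F$. All other triangles through $x_ix_{i+1}$ lie in $D^*$, and hence in $D_0$ by Claim~\ref{cl:copies}. Exactly one of them is in $F$. Thus the members of $F$ inside $D_0$ cover all but at most $\dfc(\Gamma)$ edges of $D_0$ exactly once, and Claim~\ref{cl:decomp} gives (b). Lemma~\ref{lem:sparse} is proved.

\section{Hardness of Genus in Dense Graphs}\label{sec:dense}

All three theorems will follow from the next lemma.

\begin{lemma}\label{lem:dense}
Given a sparse formula $\varphi$ with $s$ clauses, one can compute in polynomial time two connected graphs $H$ and $\widetilde H$ on $n$ vertices, with minimum degree $\Omega(n)$ and $\sqrt s\le n\le\sqrt s\cdot2^{O(\sqrt{\log s})}$, such that
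\begin{enumerate}[(a)]
\item if $\varphi$ is satisfiable, then $H$ triangulates an orientable surface and $\widetilde H$ triangulates a non-orientable surface;
\item if $G\in\{H,\widetilde H\}$ embeds in a surface of Euler genus $\gamma$, then $\gamma\ge\beta(G)+\Omega(\unsat(\varphi))$.
\end{enumerate}
\end{lemma}

\subsection{Intuition}

We start from the graph $\Gamma$ of Lemma~\ref{lem:sparse}. As in~\cite{KS}, we keep all edges distinct and let them share about $\sqrt s$ vertices. Identifying vertices causes two problems.

First, it may create new triangles, which could serve as faces and bypass the formula. We avoid this by reading the position of a vertex as a line in $\mathbb R^d$, and the vertex itself as a point on that line. Lines that meet at such a point will have direction vectors of equal length, and strict convexity will rule out a triangle formed by three different lines.

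Second, a vertex obtained from many vertices of $\Gamma$ has many rings, so the surface is pinched there. We add a constant number of large complete tripartite graphs and use the marks to splice all these rings into their triangulations. This creates many new triangles, but none of them contains a critical edge.

\subsection{Construction}

Let $d$, $\Gamma$ and $\pos$ be given by Lemma~\ref{lem:sparse}.

\paragraph*{Folding.}
Greedily compute a coloring $\chi:V(\Gamma)\to\{1,\ldots,\Lambda\}$, with $\Lambda=O(1)$ and all colors used, in which distinct vertices at distance at most $3$ get different colors. Use separate colors for the free vertices. Number the vertices at each position, and let $\iota(v)=O(d^2)$ be the number given to $v$. Thus $\pos(v)$ and $\iota(v)$ determine $v$.

Cut each position into $2d$ pieces of $d$ bits and read the pieces as integers. From now on we regard $\pos(v)$ as a pair $(\va_v,\vb_v)$ of vectors from $[2^d]^d\subseteq\Z^d$. With $\|\cdot\|$ denoting the Euclidean norm, define
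\begin{align*}
\type(v)&=\Bigl(\chi(v),\ \iota(v),\ \|\vb_v\|^2,\ \bigl\{\bigl(\chi(w),\,\pos(w)-\pos(v),\,\|\vb_w\|^2\bigr):w\in N(v)\bigr\}\Bigr),\\
f(v)&=\bigl(\type(v),\ \va_v+\chi(v)\,\vb_v\bigr).
\end{align*}
The neighbors of $v$ have distinct colors. So for each color, $\type(v)$ tells whether $v$ has a neighbor $w$ of that color, and if so, it gives $\pos(w)-\pos(v)$ and $\|\vb_w\|$.

Let $\Gamma'$ be the graph with vertex set $f(V(\Gamma))$ and edges $f(u)f(v)$ for $uv\in E(\Gamma)$, and let $n'=|V(\Gamma')|$. Its vertices inherit their colors, and with them the property of being free. The coloring is proper on $\Gamma'$.

A squared norm is at most $d4^d$, and the difference of two adjacent positions takes at most $4d^2+1$ values. Since degrees are bounded, there are $2^{O(d)}$ types. The second component of $f$ takes at most $((\Lambda+1)2^d)^d$ values. Therefore
\[n'\le2^{d^2+O(d)}\le\sqrt s\cdot2^{O(\sqrt{\log s})}.\]

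\begin{claim}\label{cl:edges}
The map $f$ induces a bijection from $E(\Gamma)$ to $E(\Gamma')$.
\end{claim}

\begin{proof}
Let $u_1v_1$ and $u_2v_2$ be edges with $f(u_1)=f(u_2)$ and $f(v_1)=f(v_2)$. As $u_1$ and $u_2$ have the same type, $\pos(v_1)-\pos(u_1)=\pos(v_2)-\pos(u_2)$. Hence we can write
\[(\va,\vb)=\pos(u_2)-\pos(u_1)=\pos(v_2)-\pos(v_1).\]
The second components of $f$ give $\va+\chi(u_1)\vb=0$ and $\va+\chi(v_1)\vb=0$. Since $\chi(u_1)\ne\chi(v_1)$, we get $\va=\vb=0$. The type includes $\iota$, so $u_1=u_2$ and $v_1=v_2$.
\end{proof}

In particular $n'\ge\sqrt s$, and the images of the marks are pairwise arc-disjoint.

\paragraph*{Blocks.}
Let $M=8n'$. For each color $j$ add a complete tripartite graph $B_j$, called a \emph{block}, with parts $X_j$, $Y_j$, $Z_j$ of size $M$. The part $X_j$ contains all vertices of $\Gamma'$ of color $j$. All other vertices of the block are new. Identify each part with $\Z_M$. For $x\in X_j$, $y\in Y_j$ and $z\in Z_j$, the faces of the block are
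\[(x,y,z)\ \text{ when } x+y+z=0,\qquad\qquad(x,z,y)\ \text{ when } x+y+z=1.\]
We call them faces of the \emph{first} and of the \emph{second kind}. Each arc of $B_j$ lies on exactly one face. We have $\pi_x(z)=-x-z\in Y_j$ and $\pi_x(y)=1-x-y\in Z_j$. Thus $\pi_x^2(z)=z+1$, and $x$ has a single ring. By cyclic symmetry the same holds in $Y_j$ and $Z_j$, so the faces form an oriented triangulation of $B_j$.

\paragraph*{Bridges.}
Process the vertices $v$ of $\Gamma$ in any order. Let $j=\chi(v)$, and let $(x,p,q)$ be the image of the mark $t_v$ under $f$. Then $x=f(v)\in X_j$, while $p$ and $q$ are free vertices outside $B_j$. Choose a face $(x,z,y)$ of $B_j$ of the second kind such that it has not been chosen before and none of
\[py,\qquad qy,\qquad qz\]
is an edge yet. Add these three edges, and call them the \emph{bridge} of $v$.

Such a face exists. There are $M$ candidates, and each of $y$ and $z$ determines the candidate. Every vertex of $\Gamma'$ lies on fewer than $n'$ images of marks, because these images are arc-disjoint. So fewer than $n'$ candidates have been chosen before, and each of $p$ and $q$ has fewer than $2n'$ bridge edges. In total fewer than $7n'<M$ candidates are excluded.

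Let $H$ consist of $\Gamma'$, the blocks and the bridges. To obtain $\widetilde H$, pick faces $(x,y,z)$ of $B_1$ and $(x',y',z')$ of $B_2$, both of the first kind and with $x,x'\notin V(\Gamma')$. Add to $H$ the six edges of the cycle $x,x',y,y',z,z'$. None of them was present in $H$.

Both graphs are connected and have $n=3\Lambda M=O(n')$ vertices. Their minimum degree is at least $2M=\Omega(n)$. The whole construction takes polynomial time.

\subsection{Structure of triangles}

\begin{claim}\label{cl:triangles}
Every triangle of $\Gamma'$ is the image of a triangle of $\Gamma$.
\end{claim}

\begin{proof}
Let the three edges be the images of $u_1v_1$, $v_2w_2$ and $w_3u_3$, where
\[f(u_1)=f(u_3),\qquad f(v_1)=f(v_2),\qquad f(w_2)=f(w_3).\]
Denote the three distinct colors involved by $\chi_u$, $\chi_v$, $\chi_w$. The vertex $u_1$ has a neighbor of color $\chi_w$, because $u_3$ has one. So does $v_1$, because $v_2$ has one. These two neighbors are at distance at most $3$, so they are the same vertex $w_1$. In the same way we find $u_2$ and $v_3$, and we obtain triangles $u_iv_iw_i$ of $\Gamma$ for $i=1,2,3$, all with colors $\chi_u,\chi_v,\chi_w$.

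Write $\pos(u_i)=(\va_i,\vb_i)$. Since $\type(v_1)=\type(v_2)$, the positions of the second triangle are a translate of the positions of the first, and $\|\vb_2\|=\|\vb_1\|$. Since $\type(u_1)=\type(u_3)$, the same is true of the third triangle, and $\|\vb_3\|=\|\vb_1\|$. Comparing the second components of $f$ now gives
\begin{align*}
(\va_1-\va_3)+\chi_u(\vb_1-\vb_3)&=0,\\
(\va_2-\va_1)+\chi_v(\vb_2-\vb_1)&=0,\\
(\va_3-\va_2)+\chi_w(\vb_3-\vb_2)&=0.
\end{align*}
The sum of these equations is
\[(\chi_u-\chi_v)\vb_1+(\chi_v-\chi_w)\vb_2+(\chi_w-\chi_u)\vb_3=0.\]
The coefficients are nonzero and add up to zero. Hence one of $\vb_1,\vb_2,\vb_3$ is a convex combination of the other two with positive weights. The three vectors have the same norm, so by strict convexity they are equal. The equations then give $\va_1=\va_2=\va_3$, so both translations are trivial. As the type includes $\iota$, we conclude that $u_1=u_3$, $v_1=v_2$ and $w_2=w_3$.
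\end{proof}

\begin{claim}\label{cl:critical}
Let $G\in\{H,\widetilde H\}$ and let $e$ be a critical edge of $\Gamma$. Then $f$ induces a bijection between the triangles of $\Gamma$ through $e$ and the triangles of $G$ through $f(e)$.
\end{claim}

\begin{proof}
The ends of $f(e)$ are not free and have different colors. Consider a vertex of a block $B_j$ that is not in $\Gamma'$. Each of its neighbors in $\Gamma'$ has color $j$, or is joined to it by a bridge edge and hence is free. So this vertex is not adjacent to both ends of $f(e)$. No edge was added between two vertices of $\Gamma'$, and therefore every triangle through $f(e)$ lies in $\Gamma'$. Claims~\ref{cl:edges} and~\ref{cl:triangles} complete the proof.
\end{proof}

\subsection{Equivalence}

We begin with part (b) of Lemma~\ref{lem:dense}. Let $G\in\{H,\widetilde H\}$ be embedded in a surface of Euler genus $\gamma$, and take the set $F$ from Lemma~\ref{lem:euler}. Let $F_0$ be the set of triangles of $\Gamma$ whose images are in $F$. By Claim~\ref{cl:critical}, a critical edge $e$ lies in as many members of $F_0$ as $f(e)$ does in $F$. By Claim~\ref{cl:edges} it follows that $\dfc(\Gamma)\le12(\gamma-\beta(G))$. Now Lemma~\ref{lem:sparse}(b) gives the required bound.

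For part (a), let $\varphi$ be satisfiable and take the oriented triangulation of $\Gamma$ from Lemma~\ref{lem:sparse}(a). By Claim~\ref{cl:edges} its image is a face system of $\Gamma'$, in which a vertex $x$ has one ring for each $v\in f^{-1}(x)$. Add the faces of all blocks. We obtain a face system of $H$ without the bridges, and all its faces are triangles. We now insert the bridges one at a time and maintain the following property, which holds at the start.

\begin{invariant}[Rings]\label{inv:rings}
Each vertex $x$ has one ring that contains all its neighbors in its block. In addition it has one separate ring for each $v\in f^{-1}(x)$ whose bridge has not been inserted, and this ring contains $f(N(v))$. There are no other rings.
\end{invariant}

Consider the bridge of $v$, with $x,p,q,y,z$ as in its construction. The faces $(x,p,q)$ and $(x,z,y)$ are still present, since different bridges use different faces. Replace these two faces by
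\[(x,p,y),\qquad(p,q,y),\qquad(q,z,y),\qquad(q,x,z).\]
The four new faces traverse the six arcs of the two old faces and the six arcs of the bridge, each exactly once. The permutations change only as follows.
\[
\begin{array}{c|l|l}
\text{vertex}&\text{before}&\text{after}\\\hline
p&x\mapsto q&x\mapsto y\mapsto q\\
q&p\mapsto x&p\mapsto y\mapsto z\mapsto x\\
y&z\mapsto x&z\mapsto q\mapsto p\mapsto x\\
z&x\mapsto y&x\mapsto q\mapsto y\\
x&q\mapsto p,\quad y\mapsto z&q\mapsto z,\quad y\mapsto p
\end{array}
\]
At $p$, $q$, $y$ and $z$, new neighbors are inserted into an existing ring. At $x$, the vertex $q$ was on the ring of $v$ and the vertex $y$ was on the ring of the block. Exchanging their images merges these two rings. So Invariant~\ref{inv:rings} is preserved. After the last bridge every vertex has a single ring, and we have an oriented triangulation of $H$.

Faces of the first kind have not been touched. In particular, the faces $(x,y,z)$ and $(x',y',z')$ used to define $\widetilde H$ are present. Remove their interiors and attach the annulus made of the triangles
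\[xyx',\quad x'yy',\quad yzy',\quad y'zz',\quad zxz',\quad z'xx'.\]
The result is a surface triangulated by $\widetilde H$. Suppose that it is orientable. The old surface without the two faces is connected, so we may assume that it keeps its orientation. Then the annulus traverses the arcs $x\to y$ and $x'\to y'$. The first of these forces the face $(x,y,x')$, which in turn forces $(x',y,y')$. The latter traverses $y'\to x'$, a contradiction. This proves Lemma~\ref{lem:dense}.

\subsection{Proofs of Theorems~\ref{th:main}, \ref{th:apx} and~\ref{th:sparse}}

Let $\alpha$ be the constant in the minimum degree bound of Lemma~\ref{lem:dense}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Lemmas~\ref{lem:tovey} and~\ref{lem:dense} to a $3$-CNF formula with $s$ clauses. If it is satisfiable, then $H$ triangulates an orientable surface of Euler genus $\beta(H)$, and $\widetilde H$ triangulates a non-orientable surface of Euler genus $\beta(\widetilde H)$. Otherwise neither graph $G$ embeds in a surface of Euler genus at most $\beta(G)$, and in particular neither triangulates a surface. So solving any of the listed problems on $H$ or on $\widetilde H$ decides the formula. Since $n\le s^{1/2+o(1)}$, an algorithm with running time $2^{O(n^{2-\varepsilon})}$, where we may assume $\varepsilon<1$, would do this in time $2^{O(s^{1-\varepsilon/3})}$. This contradicts SH.
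\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:apx}]
Apply Lemma~\ref{lem:dense} to a formula from Lemma~\ref{lem:pcp}. In the first case $H$ has genus $\beta(H)/2\le n^2$. In the second case its genus is at least $\beta(H)/2+\Omega(s)$. The ratio of the two values is $1+\Omega(s/n^2)$. As $n^2\le s\cdot2^{O(\sqrt{\log s})}$ and $s\le n^2$, it exceeds $1+2^{-c\sqrt{\log n}}$ for a large enough constant $c$.

For $\varepsilon=2^{-c\sqrt{\log n}}$ we have $(1/\varepsilon)^{o(\log(1/\varepsilon))}=n^{o(1)}$. A scheme with the stated running time would therefore solve an NP-hard problem in time $2^{n^{o(1)}}$. It would then solve $3$-SAT in time $2^{s^{o(1)}}$, contradicting SH.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sparse}]
Dell and van Melkebeek~\cite{DvM} proved the following for every $\delta>0$. Unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$, no polynomial-time algorithm maps $3$-SAT instances with $N$ variables to equivalent instances, of any fixed problem, with $O(N^{3-\delta})$ bits. A $3$-CNF formula with $N$ variables has $O(N^3)$ distinct clauses. Lemmas~\ref{lem:tovey} and~\ref{lem:dense} turn it into the question whether a graph $H$ on $n\le N^{3/2+o(1)}$ vertices has genus at most $\lfloor\beta(H)/2\rfloor$. Compressing this question to $O(n^{2-\varepsilon})$ bits, where again $\varepsilon<1$, would give an instance with $O(N^{3-\varepsilon})$ bits.
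\end{proof}

\section{Conclusions and further research}

Under SH, the time needed to compute the genus of an $n$-vertex graph is $2^{n^{2\pm o(1)}}$, in the sense that the exponent $2$ can be reached and cannot be lowered. Our reduction loses a factor of $2^{O(\sqrt{\log s})}$ in the number of vertices. Folding cannot bring this down to a constant: every edge of $\Gamma'$ lies in at least one and at most $O(1)$ triangles, and such a graph has $o(|V(\Gamma')|^2)$ edges by the theorem of Ruzsa and Szemer\'edi~\cite{RS}. The same factor determines the bound in Theorem~\ref{th:apx}, and the optimal dependence on $\varepsilon$ for dense graphs remains unknown.

It would also be interesting to find the right exponent for bipartite graphs. The shortest faces there are quadrilaterals. A graph in which every edge lies in a bounded number of $4$-cycles has only $O(n^{3/2})$ edges, so reaching the exponent $2$ seems to need a different way of controlling the faces.

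\end{document}
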